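\documentclass{article}
\usepackage{latexsym}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand\beginpf{\noindent \emph{Proof: }}
\newcommand\eprf{\hfill$\Box$\medskip}
\newcommand\remark{\noindent \emph{Remark: }}
\newcommand\arr{\mathbb{R}}
\newcommand\scrM{{\cal M}}
\newcommand\scrP{{\cal P}}
\newcommand\HD{\mathrm{HD}}
\newcommand\one{\mathbf{1}}

\newtheorem{thm}{Theorem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{Monotonicity of multipliers and pressure for unimodal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the real quadratic family, and in the family $|x|^\ell + c$ for any real $\ell>1$, the multiplier of every real repelling cycle is a strictly monotone function of the parameter. So is the Lyapunov exponent of every invariant measure on an expanding set. It follows that the pressure of the potential $-t\log|Df|$ is monotone in the parameter for each $t \leq 0$, and strictly so for quadratic maps when $t<0$. The proof uses real variables only.
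\end{abstract}

\section*{Introduction}

The subject of this note is a monotonicity property of the families $f_c(x) = |x|^\ell + c$, among them the real quadratic family: as the parameter moves in the direction of increasing entropy, every repelling cycle becomes strictly more repelling.

This is Theorem \ref{thm:main}, our main result. It holds for every real $\ell>1$ and at every parameter, and it extends from cycles to all invariant measures on expanding sets. In Proposition \ref{prop:pressure} we deduce that the pressure of $-t\log|Df_c|$ is monotone in $c$ for every $t\leq 0$. For quadratic maps and $t<0$ it is strictly monotone, unlike the entropy, which is constant on every interval of hyperbolic parameters. In Proposition \ref{prop:windows} we turn to the hyperbolic sets responsible for the phase transitions found by Dobbs \cite{Dobbs}. Their pressure at each $t \neq 0$ is strictly monotone in the parameter, and so is their Hausdorff dimension, when it is positive.

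For a fixed map, the dependence of the pressure on $t$ is described in \cite{Dobbs} and \cite{PRL}. Monotonicity in the map has been studied at $t=0$, where the pressure is the topological entropy. For $\ell = 2$, monotonicity of entropy is a theorem of Douady and Hubbard, Milnor and Thurston, and Sullivan (see \cite{MT}), and Tsujii \cite{Tsujii} gave a short proof. Levin, Shen and van Strien \cite{LSvS} treat further families, and a recent preprint of Benedicks and Rodrigues \cite{BR} states the result for all $\ell>1$. These works rely on complex analysis. The case $t=0$ of Proposition \ref{prop:pressure} recovers monotonicity of entropy, and we do not claim that case as new.

Monotonicity of entropy concerns which orbits exist, and says nothing about their multipliers. By the multiplier theorem of Douady and Hubbard \cite{DH}, the multiplier of a real quadratic cycle is monotone for as long as the cycle is attracting. Levin \cite{Levin} expressed the derivative of a multiplier through a transfer operator, and carried univalence a little way outside the unit disc, by an amount depending on the period. In the complex plane multipliers have many critical points, which equidistribute on the boundary of the Mandelbrot set \cite{FG}. As far as we know, monotonicity of repelling multipliers is new already for $\ell=2$ and $c \in [-2,0]$.

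Fix a real number $\ell>1$. When $\ell=2$, the map $f_c$ is conjugate to $x\mapsto ax(1-x)$ with $c = a/2 - a^2/4$, so decreasing $c$ means increasing $a \geq 1$. We consider only parameters for which $f_c$ has a repelling fixed point $\beta = \beta_c>0$. Every point with $|x|>\beta$ then escapes to infinity. A cycle of period $n$ has \emph{multiplier} $\lambda = Df_c^n(x)$, where $x$ is any of its points, and is \emph{repelling} if $|\lambda|>1$. A compact, forward-invariant set $X$ is \emph{expanding} if $|Df_c^k|>1$ on $X$ for some $k \geq 1$. A parameter is \emph{hyperbolic} if the orbit of $0$ tends to infinity or to a cycle with $|\lambda|<1$.

Suppose $X$ is an expanding set, or a cycle with $\lambda \neq 0,1$. The implicit function theorem in $C(X)$ gives, for $c'$ near $c$, an embedding $\pi_{c'} : X \to \arr$ depending analytically on $c'$, with $\pi_c = \mathrm{id}$ and $f_{c'}\circ \pi_{c'} = \pi_{c'}\circ f_c$. We call $\pi_{c'}(X)$ the \emph{continuation} of $X$. An invariant measure $\mu$ on $X$ is continued as $(\pi_{c'})_*\mu$.

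Write $h_\mu$ for the entropy of an invariant probability measure $\mu$ and $\chi_\mu = \int \log|Df_c|\,d\mu$ for its Lyapunov exponent. Let $\scrM_c$ be the set of ergodic measures with $\chi_\mu>0$, and put
$$
\scrP_c(t) := \sup_{\mu\in\scrM_c}\,(h_\mu - t\chi_\mu).
$$
For $t\leq 0$ this is the usual variational pressure, by Ruelle's inequality. For quadratic maps the point mass at $\beta$ dominates once $t$ is sufficiently negative \cite{Dobbs}. We therefore also consider $\scrP^*_c(t)$, the supremum with that one measure left out (and $\sup\emptyset = -\infty$). For an expanding set $X$, we write $\scrP(t,X)$ for the supremum over the measures carried by $X$.

Away from $0$, the map $f_c$ has negative Schwarzian derivative. We use three standard facts, for which see \cite{dMvS}.
\begin{itemize}
\item On an interval free of critical points of $f_c^k$, the function $|Df_c^k|^{-1/2}$ is strictly convex. For an inverse branch $\phi$ of $f_c^k$, the function $|D\phi|^{-1/2}$ is strictly concave.
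\item The immediate basin of a non-repelling cycle contains $0$ (Singer).
\item A compact, forward-invariant set which avoids $0$, and all of whose cycles are repelling, is expanding (Ma\~n\'e \cite{Mane}).
\end{itemize}
Only the first is needed for Theorem \ref{thm:main}.

Let us describe the argument informally. For a repelling cycle $O$ of $f = f_c$,
$$
\frac{d}{dc}\log|\lambda| = -(\ell-1)\sum_{x\in O}\frac1x\sum_{k\geq1}\frac{1}{Df^k(x)},
$$
and the terms on the right have both signs. Up to a factor equal to the period, this is the value at $v=1$ of a linear functional $\Lambda(v)$, the response of the Lyapunov exponent to the perturbation $f+\varepsilon\, v\circ f$. The functional does not change when the vector field $v$ is pulled back by $f$. It is classical, and in the quadratic case it is essentially the residue pairing with the rational function used in \cite{Levin}.

We evaluate $\Lambda$ on \emph{ramps}, which are increasing arcs of parabolas that are flat at one end and jump down at the other. The pull-back of a ramp is a positive combination of ramps. This is an infinitesimal relative of the negative Schwarzian condition. The jumps are transported by the Perron--Frobenius operator, and they leak away because the cycle misses a neighbourhood of the critical point. If nothing else happened, $\Lambda$ would be non-negative on all ramps. Invariant cones of vector fields have been used before, by Eckmann and Epstein \cite{EE}, to bound the Feigenbaum eigenvalue for arbitrary $\ell$.

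The obstacle is that a ramp may straddle the critical value, and then its pull-back can have a pole of the wrong sign. To remove it we consider the fields $\psi_y(x) = -(y-x)_+^2$, and suppose that $\Lambda(\psi_y)$ vanishes for a first time. Multiples of that particular $\psi_y$ can be added at no cost, and they cancel every bad pole without altering any jump. Positivity on ramps then forces $\Lambda(\psi_y)>0$, so there was no first zero. For large $y$, the field $\psi_y$ is close to a negative constant, which is the perturbation we want.

\section*{Results}

We begin with the linear theory. Until the end of the proof of Proposition \ref{prop:key}, the parameter $c$ is fixed and $f=f_c$. We also fix an ergodic invariant probability measure $\mu$ whose support $X$ is either an expanding set or a cycle with negative multiplier. This covers every cycle with $\lambda\notin[0,1]$. We have $0\notin X$ and $f(X)=X$. Put
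$$
g(y) := (y-c)^{1/\ell}, \qquad m := \min X > c, \qquad r := g(m).
$$
Then $X$ misses $(-r,r)$ and contains at least one of the points $\pm r$.

A \emph{field} is a piecewise $C^1$ function $v$, defined near $X$, with no break point at an atom of $\mu$. Its \emph{pull-back} is the field $f^*v := (v\circ f)/Df$. The equation
\begin{equation}\label{eqn:U}
U\circ f = Df\cdot U + v\circ f
\end{equation}
has a unique bounded solution $U_v$ on $X$. If $X$ is expanding, or a cycle of period $n$, it is given respectively by
\begin{equation}\label{eqn:Uv}
U_v = -\sum_{k\geq1}\frac{v\circ f^k}{Df^k}, \qquad
U_v = -\frac{1}{1-\lambda^{-1}}\sum_{k=1}^{n}\frac{v\circ f^k}{Df^k}.
\end{equation}

\begin{dfn}
For a field $v$, set
$$
\Lambda(v) := \int \Big( Dv(x) + \frac{\ell-1}{x}\,U_v(x)\Big)\,d\mu(x).
$$
\end{dfn}

\begin{lem}\label{lem:basic}
The derivative with respect to the parameter of the Lyapunov exponent of the continuation of $\mu$ is $\Lambda(1)$. There is a constant $K>0$ such that, for every field $v$,
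$$
\Lambda(f^*v) = \Lambda(v) \qquad\mbox{and}\qquad \Lambda(v)\geq\int \big(Dv - K|v|\big)\,d\mu.
$$
\end{lem}
\beginpf
Differentiating $f_{c'}\circ\pi_{c'} = \pi_{c'}\circ f$ at $c'=c$ shows that the derivative of $\pi_{c'}$ is $U_1$. Since $D\log|Df|(x) = (\ell-1)/x$, the first statement follows.

From (\ref{eqn:U}) one gets $U_{f^*v} = U_v + f^*v$. Also
$$
D(f^*v) = Dv\circ f - \frac{\ell-1}{x}\,f^*v.
$$
As $\mu$ is invariant, $\Lambda(f^*v)=\Lambda(v)$. Finally, (\ref{eqn:Uv}) and invariance bound $\int|U_v|\,d\mu$ by a constant times $\int|v|\,d\mu$, and $|x|\geq r$ on $X$.
\eprf

In what follows, $(q,p)$ and $[q,p]$ denote the intervals with endpoints $q$ and $p$, in whichever order these come.

\begin{dfn}
The \emph{ramp} with \emph{foot} $q$ and \emph{edge} $p$ is the function
$$
e_{q,p}(x) := (x-q)\,|x-q|\;\one_{(q,p)}(x).
$$
Its \emph{interval} is $(q,p)$ and its \emph{height} is $(p-q)^2$.
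\end{dfn}

A ramp is $C^1$ except at its edge. There it drops by its height as $x$ increases, whichever side the foot is on. Edges will never be atoms of $\mu$, so ramps are fields. Lemma \ref{lem:basic} gives
\begin{equation}\label{eqn:ramp}
\Lambda(e_{q,p}) \geq \int_{(q,p)} |x-q|\,\big(2-K|x-q|\big)\,d\mu(x) \geq -K(p-q)^2.
\end{equation}

\begin{lem}\label{lem:pullback}
Let $p>c$ and $a=g(p)$. The following identities hold away from $0$ and $\pm a$.
\begin{enumerate}
\item If $q\geq c$ and $s=g(q)$, then
$$
f^*e_{q,p} = \int_{[s,a]} \big(e_{\sigma,a}+e_{-\sigma,-a}\big)\,d\nu_s(\sigma),
$$
where $\nu_s$ is the positive measure
$$
\nu_s := \ell s^{\ell-1}\delta_s + \frac{\ell^2-1}{2}\,\frac{|\sigma^{2\ell}-s^{2\ell}|}{\sigma^{\ell+2}}\,d\sigma .
$$
\item
$\displaystyle f^*\big((x-c)\one_{(c,p)}\big) = \frac{1}{4\ell a}\big(e_{-a,a}+e_{a,-a}\big).$
\end{enumerate}
In both cases, the weighted sum of the heights of the ramps with edge $a$ equals the drop of the original field at $p$ divided by $Df(a)$. The same holds for the ramps with edge $-a$.
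\end{lem}
\beginpf
Pull-backs are odd functions and $e_{-\sigma,-a}(x) = -e_{\sigma,a}(-x)$, so in the first identity we may assume $x>0$. Both sides vanish outside $(s,a)$. On $(s,a)$ the left side is $\mathrm{sgn}(a-s)\,W$, where
$$
W(x) := \frac{(x^\ell-s^\ell)^2}{\ell x^{\ell-1}} = \frac1\ell\big(x^{\ell+1}-2s^\ell x+s^{2\ell}x^{1-\ell}\big).
$$
We have $W(s)=DW(s)=0$ and $D^2W(s) = 2\ell s^{\ell-1}$, while
$$
D^3W(x) = (\ell^2-1)\,\frac{x^{2\ell}-s^{2\ell}}{x^{\ell+2}}
$$
has the sign of $x-s$. (If $s=0$, it is integrable at $0$.) Taylor's formula therefore reads
$$
W(x) = \int_{[s,x]}(x-\sigma)^2\,d\nu_s(\sigma)
$$
on both sides of $s$. This is the first identity. Taking $x=a$ shows that the total height is $W(a) = (p-q)^2/Df(a)$.

In the second identity both sides equal $x/\ell$ on $(-a,a)$ and vanish outside it. The weighted height at each edge is $a/\ell = (p-c)/Df(a)$.
\eprf

By (\ref{eqn:Uv}) and Fubini's theorem, $\Lambda$ may be applied under the integral sign in Lemma \ref{lem:pullback}. Now set
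$$
\psi_y(x) := -(y-x)_+^2, \qquad F(y) := \Lambda(\psi_y).
$$
The function $F$ is continuous and vanishes for $y\leq m$. If $p<m<y$, then $\psi_y$ agrees with $e_{y,p}$ near $X$. So, by (\ref{eqn:ramp}), $F$ is positive just to the right of $m$. For cycles we need slightly more.

\begin{lem}\label{lem:firstgap}
Suppose $X$ is a cycle of period $n\geq2$, and let $m'$ be its second smallest point. Then $F>0$ on $(m,m']$.
\end{lem}
\beginpf
Let $x_0=m, x_{-1},\ldots,x_{-n}=m$ be the backward orbit of $m$ in $X$. Pull back $J_0=(m,m')$ along this orbit to get intervals $J_k$. Each $J_k$ has $x_{-k}$ as an endpoint and contains no point of $X$. For $k<n$ this forces $J_k\subset(m,\infty)$, so the closure of $J_k$ avoids $c$ and the next pull-back is defined. Thus the inverse branch $\phi$ of $f^n$ fixing $m$ is a diffeomorphism on $[m,m']$. If $\lambda>0$, then $J_n\subset J_0$.

By the chain rule,
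$$
N := \frac{D^2\phi(m)}{D\phi(m)} = -\sum_{k=1}^n\frac{\ell-1}{x_{-k}\,Df^k(x_{-k})}.
$$
For $m<y\leq m'$, the field $\psi_y$ and its derivative vanish on $X\setminus\{m\}$. Hence (\ref{eqn:Uv}) gives
$$
nF(y) = (y-m)\Big(2-\frac{N(y-m)}{1-\lambda^{-1}}\Big).
$$
Put $d=m'-m$. Since $1-\lambda^{-1}>0$, it suffices to show that $Nd<2(1-\lambda^{-1})$.

The function $|D\phi|^{-1/2}$ is strictly concave, so it lies below its tangent at $m$:
$$
0<|D\phi(x)|^{-1/2}<|\lambda|^{1/2}\big(1-N(x-m)/2\big) \qquad\mbox{for } m<x\leq m'.
$$
In particular $Nd<2$, which settles the case $\lambda<0$. If $\lambda>1$, integrating gives
$$
d\geq|J_n| = \int_m^{m'}|D\phi| > \frac{d}{\lambda\,(1-Nd/2)},
$$
and this is the required inequality.
\eprf

The next proposition is the heart of the paper.

\begin{prop}\label{prop:key}
If $\mu$ is not a point mass, then $F(y)>0$ for every $y>m$.
\end{prop}
\beginpf
Suppose not, and let $y$ be the first zero of $F$ to the right of $m$. Thus $F(y)=0$ and $F\geq0$ on $(-\infty,y]$. Put $M := \mu((-\infty,y))>0$ and $s := g(y)>r$.

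\smallskip
\emph{Admissible intervals.}
Call an interval $H\subset(-\infty,y)$ \emph{full} if $\mu(H)=M$. Call an open interval $J$ \emph{admissible} if no iterate $f^k$, $k\geq0$, maps a full interval injectively into $J$. A ramp is admissible if its interval is. We need four properties.
\begin{itemize}
\item[(a)] Open subintervals of admissible intervals are admissible. If $J\subset(c,\infty)$ is admissible, then so are $g(J)$ and $-g(J)$.
\item[(b)] If $\mu(J)<M$, then $J$ is admissible.
\item[(c)] If $J$ is admissible, contains $m$ and has right endpoint $p$, then $p<y$ and $\mu((-\infty,p))<M$.
\item[(d)] The intervals $(0,s)$ and $(-s,0)$ are admissible.
\end{itemize}
Property (a) is immediate from the definition, and (b) follows from the invariance of $\mu$. Property (c) holds because $J\cap(-\infty,y)$ is not full.

For (d), suppose $f^k$ maps a full interval $H$ injectively into $(0,s)$ or $(-s,0)$. Then $\varphi := f^{k+1}$ is strictly monotone on $H$ and maps it into $(-\infty,y)$. The measure $\varphi_*(\mu|_H)$ is at most $\mu$, has mass $M$ and is carried by $(-\infty,y)$. It therefore equals $\mu|_H$. So almost every point of $H$ stays in $H$ under $\varphi$ and is recurrent for $\varphi^2$. Its $\varphi^2$-orbit is a monotone sequence, so the point is periodic. By ergodicity $X$ is a cycle, of period $n \geq 2$ say.

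By Lemma \ref{lem:firstgap}, $X\cap H$ has at least two points. As $\varphi$ permutes them, it maps their convex hull $H'$ homeomorphically onto itself. Consequently all iterates of $f$ are injective on $H'$. The map $f^n$ fixes both endpoints of $H'$, so it is an increasing diffeomorphism of $H'$. Then $\lambda>0$, and so $\lambda>1$ by our assumption on $X$. Convexity of $|Df^n|^{-1/2}$ gives $Df^n\geq\lambda>1$ on all of $H'$, which is absurd. This proves (d).

\smallskip
\emph{The defect.}
If $p$ is not an atom of $\mu$, let $\theta(p)$ be the smallest non-negative number such that
$$
\Lambda(e_{q,p})\geq-\theta(p)\,(p-q)^2
$$
for every admissible ramp with edge $p$. At atoms put $\theta=0$. By (\ref{eqn:ramp}), $0\leq\theta\leq K$. By (a) and continuity in $q$, it is enough to test rational $q$, so $\theta$ is a Borel function. We claim that
\begin{align}
\theta(p) &= 0 && \mbox{for } p<m, \label{eqn:left}\\
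\theta(p) &\leq \frac{\theta(a)+\theta(-a)}{Df(a)} && \mbox{for } p>m, \mbox{ where } a=g(p). \label{eqn:right}
\end{align}
Let $e_{q,p}$ be an admissible ramp, with $p$ not an atom. Then $\pm a$, when defined, are not atoms either.

Suppose first that $p<m$. If $q\leq m$, then $\Lambda(e_{q,p})=0$. If $q>m$, then $q<y$ by (c), and $\Lambda(e_{q,p}) = F(q)\geq0$. This proves (\ref{eqn:left}).

Suppose next that $p>m$ and $q\geq c$. By Lemma \ref{lem:pullback}, $f^*e_{q,p}$ is a positive combination of ramps with edges $\pm a$, of total height $(p-q)^2/Df(a)$ at each edge. These ramps are admissible by (a). Since $\Lambda$ is invariant under pull-back,
\begin{equation}\label{eqn:step}
\Lambda(e_{q,p}) \geq -\frac{\theta(a)+\theta(-a)}{Df(a)}\,(p-q)^2.
\end{equation}

There remains the case $q<c<m<p$, where the ramp straddles the critical value. By (c), $p<y$ and $\mu((-\infty,p))<M$. Write
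$$
\xi = x-c, \qquad \delta = c-q, \qquad A = p-c, \qquad B = y-c,
$$
so that $\delta>0$ and $0<A<B$. On $(c,\infty)\setminus\{p\}$ we have
\begin{equation}\label{eqn:cancel}
e_{q,p} = \frac{\delta^2}{B-A}\Big(\frac{\psi_p}{A}-\frac{\psi_y}{B}\Big) + v,
\end{equation}
where
$$
v := \frac{\delta^2}{B(B-A)}\,e_{y,p} + \Big(1+\frac{\delta^2}{AB}\Big)e_{c,p} + 2\delta\,\xi\,\one_{(c,p)}.
$$
Indeed, to the right of $p$ the terms in $\psi_y$ and $e_{y,p}$ cancel and the others vanish. On $(c,p)$ the left side is $(\xi+\delta)^2$, and (\ref{eqn:cancel}) reduces to the identity
$$
\frac{(B-\xi)^2}{B(B-A)}-\frac{(A-\xi)^2}{A(B-A)} = 1-\frac{\xi^2}{AB}.
$$

Since $F(p)\geq0$ and $F(y)=0$, equation (\ref{eqn:cancel}) gives
$$
\Lambda(e_{q,p})\geq\Lambda(v)=\Lambda(f^*v).
$$
The fields $\psi_p$ and $\psi_y$ are continuous, so $v$ drops by exactly $(p-q)^2$ at $p$. Lemma \ref{lem:pullback} applies to each of the three terms of $v$. It shows that $f^*v$ is a positive combination of ramps with edges $\pm a$, of total height $(p-q)^2/Df(a)$ at each edge. The interval of each of these ramps lies in $(-a,a)$ or in $f^{-1}((p,y))$. Now
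$$
\mu((-a,a)) = \mu((-\infty,p))<M, \qquad \mu\big(f^{-1}((p,y))\big) = \mu((p,y))<M,
$$
the latter because $m<p$ and $m$ belongs to the support of $\mu$. So all these ramps are admissible by (b). Hence (\ref{eqn:step}) holds in this case too, and (\ref{eqn:right}) is proved.

\smallskip
\emph{Conclusion.}
Take $R>\beta$, so that $r<g(R)<R$. Integrate (\ref{eqn:right}), substitute $p=f(a)$ and use (\ref{eqn:left}):
$$
\int_{-R}^{R}\theta = \int_m^R\theta \leq \int_{r<|x|<g(R)}\theta \leq \int_{-R}^R\theta-\int_{-r}^r\theta .
$$
As $\theta$ is bounded and non-negative, it vanishes at Lebesgue almost every point of $(-r,r)$. Choose $a\in(0,r)$ with $\theta(a)=\theta(-a)=0$.

Since $c<f(a)<m$, the field $\psi_y$ agrees with $e_{y,f(a)}$ near $X$. Lemmas \ref{lem:basic} and \ref{lem:pullback} give
$$
F(y) = \int_{[a,s]}\big(\Lambda(e_{\sigma,a})+\Lambda(e_{-\sigma,-a})\big)\,d\nu_s(\sigma).
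$$
These ramps are admissible by (a) and (d), so both terms of the integrand are non-negative. Let $r<\sigma<\min(s,r+2/K)$. Every point of $X$ in the interval of $e_{\sigma,a}$ or of $e_{-\sigma,-a}$ is then at distance less than $2/K$ from the foot. One of the two intervals has positive measure, because $r$ or $-r$ belongs to $X$. By (\ref{eqn:ramp}), the integrand is strictly positive for such $\sigma$. The measure $\nu_s$ has positive density there, so $F(y)>0$, a contradiction.
\eprf

We can now state and prove the main result.

\begin{thm}\label{thm:main}
Let $\ell>1$ and $f_c(x)=|x|^\ell+c$.
\begin{enumerate}
\item Suppose $f_{c_0}$ has a real cycle whose multiplier is not in $[0,1]$. Then this cycle has an analytic continuation to all $c\leq c_0$, with constant period and itinerary, and its multiplier satisfies
$$
\frac{d}{dc}\,|\lambda(c)|<0 \qquad\mbox{for all } c\leq c_0.
$$
\item Suppose $X$ is an expanding set for $f_{c_0}$. Then there is $\kappa>0$ such that, for all $c$ in some neighbourhood of $c_0$ and every invariant probability measure on $X$, the continuation $\mu_c$ of the measure satisfies
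$$
\frac{d}{dc}\,\chi_{\mu_c}\leq-\kappa .
$$
\end{enumerate}
\end{thm}
\beginpf
We first show that $\Lambda(1)<0$ for every $c$ and $\mu$ of the kind considered above.

If $\mu$ is the point mass at a fixed point $x$, then
$$
\Lambda(1) = \frac{\ell-1}{x\,(1-\lambda)}.
$$
This is negative, since $\lambda>1$ if $x>0$ and $\lambda<0$ if $x<0$.

Assume that $\mu$ is not a point mass. As $f$ is increasing on $[0,\infty)$, the set $X$ contains negative points, so $c<0$. By Proposition \ref{prop:key}, $F\geq0$ everywhere. For $q\geq c$ put $L(q) := \Lambda\big((x-q)_+^2\big)$. We claim that $L(c)\geq0$.

Recall that $X\subset[-\beta,\beta]$. By (\ref{eqn:ramp}), $L(q)\geq0$ whenever $q\geq\beta-2/K$. Fix $p>\beta$, so that $a=g(p)>\beta$ too, and let $c \leq q<\beta$. Near $X$ we have
$$
(x-q)_+^2 = e_{q,p}, \qquad e_{\sigma,a} = (x-\sigma)_+^2, \qquad e_{-\sigma,-a} = \psi_{-\sigma}
$$
for $0\leq\sigma<a$. Lemmas \ref{lem:basic} and \ref{lem:pullback} give
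$$
L(q) = \int_{[g(q),a]}\big(L(\sigma)+F(-\sigma)\big)\,d\nu_{g(q)}(\sigma).
$$
So $L(q)\geq0$ as soon as $L\geq0$ on $[g(q),\infty)$. Because $c<0$, we have $g(q)>q$ on $[c,\beta)$, with a uniform margin on compact subsets. Finitely many steps therefore give $L(c)\geq0$.

Write $\xi=x-c$ again. We have $f^*\xi = x/\ell = (\xi+c)/\ell$, so invariance of $\Lambda$ yields
$$
\Lambda(\xi) = \frac{c}{\ell-1}\,\Lambda(1).
$$
Take $y>\beta$ and $B=y-c$. Near $X$ we have $\psi_y = -B^2+2B\xi-\xi^2$. Hence
$$
0<F(y) = -\Big(B^2+\frac{2|c|B}{\ell-1}\Big)\Lambda(1)-L(c),
$$
and $\Lambda(1)<0$ as required.

For the second statement of the theorem, note that
$$
\frac{d}{dc}\,\chi_{\mu_c} = \int\frac{\ell-1}{\pi_c}\,\frac{d\pi_c}{dc}\,d\mu
$$
is jointly continuous in $c$ and $\mu$. At $c_0$ it is negative for every ergodic $\mu$ on $X$, by Lemma \ref{lem:basic} and what we have just shown. It is therefore negative for every invariant $\mu$. Compactness of the set of invariant measures provides $\kappa$ and the neighbourhood.

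For the first statement, we now know that $d|\lambda|/dc<0$ whenever $\lambda\notin[0,1]$. So, as $c$ decreases, the multiplier moves away from $[0,1]$. Suppose the continuation is defined on $(c_*,c_0]$ with $c_*$ finite, and let $n$ be the period. The points of the cycle remain bounded. Any limit of them as $c\to c_*$ is a solution of $f_{c_*}^n(x)=x$ with $Df_{c_*}^n(x)\notin[0,1]$. By the implicit function theorem the continuation extends through $c_*$. The period cannot drop, since the solution of $f_c^n(x)=x$ is locally unique. The itinerary cannot change, since $\lambda\neq0$.
\eprf

\remark For $\ell=2$, Theorem \ref{thm:main} and the multiplier theorem of \cite{DH} together show that the multiplier of a real cycle is strictly monotone over its whole life. Starting from the value $1$, it either increases or decreases for ever. In particular, the multiplier of one repelling cycle with a given itinerary determines the parameter along its continuation.

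\medskip

We pass to the pressure. The \emph{itinerary} of a point is the sequence of signs of its iterates.

\begin{prop}\label{prop:pressure}
Let $c'<c$. There is $\varepsilon\geq0$ with the following property. For each $\mu\in\scrM_c$ there is $\mu'\in\scrM_{c'}$, with the same distribution of itineraries, such that
$$
h_{\mu'}=h_\mu \qquad\mbox{and}\qquad \chi_{\mu'}\geq\chi_\mu+\varepsilon .
$$
Consequently, for all $t\leq0$,
$$
\scrP_{c'}(t)\geq\scrP_c(t)+\varepsilon|t| \qquad\mbox{and}\qquad \scrP^*_{c'}(t)\geq\scrP^*_c(t)+\varepsilon|t|.
$$
One can take $\varepsilon>0$ if $(c',c)$ contains a hyperbolic parameter. For $\ell=2$ this is always the case.
\end{prop}
\beginpf
By Theorem \ref{thm:main}, each repelling cycle of $f_c$ continues to $c'$, and its exponent increases on the way. Let $\varepsilon\geq0$ be a common lower bound for these increases.

Suppose $c''\in(c',c)$ is hyperbolic. Consider the points whose orbit under $f_{c''}$ is bounded and does not converge to an attracting cycle with $0$ in its basin. They form a compact invariant set which avoids $0$ and contains all repelling cycles. By the theorems of Singer and Ma\~n\'e this set is expanding. The second part of Theorem \ref{thm:main} shows that all repelling cycles gain a definite amount of exponent as the parameter passes $c''$. So we can take $\varepsilon>0$. For $\ell=2$, hyperbolic parameters are dense \cite{GS,Lyubich}.

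Now let $\mu\in\scrM_c$. We approximate it by cycles, following Katok \cite{Katok} and Ledrappier \cite{Ledrappier}. Take a backward orbit $(x_{-k})_{k\geq0}$ which is typical for the natural extension of $\mu$. Since $\log|x|$ is $\mu$-integrable,
$$
\frac1k\log|x_{-k}|\to0 \qquad\mbox{and}\qquad \frac1k\log|Df_c^k(x_{-k})|\to\chi_\mu>0.
$$
The numbers $|x_{-k}\,Df_c^k(x_{-k})|^{-1}$ are therefore summable. By the usual distortion estimate, there is an interval $V$ centred at $x_0$ on which all the inverse branches sending $x_0$ to $x_{-k}$ are defined, with distortion at most $2$. For infinitely many $k$, the point $x_{-k}$ lies in the middle half of $V$. For large such $k$, the branch contracts $V$ into itself. Its fixed point lies on a repelling cycle. Along these $k$, the invariant measures $\mu_k$ on the cycles converge to $\mu$, and $\chi_{\mu_k}\to\chi_\mu$.

Continue the cycles to $c'$, and let $\nu$ be a weak limit of the resulting measures. It is $f_{c'}$-invariant. Since $\log|Df_{c'}|$ is upper semicontinuous, $\chi_\nu\geq\chi_\mu+\varepsilon$. In particular neither $\mu$ nor $\nu$ gives mass to the preimages of $0$, and off these preimages the itinerary is a continuous function of the point. Continuation preserves itineraries, so $\mu$ and $\nu$ have the same distribution of itineraries. That distribution is ergodic, so it is shared by almost every ergodic component of $\nu$. Choose such a component $\mu'$ with $\chi_{\mu'}\geq\chi_\nu$.

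The points with a given itinerary form an interval on which all iterates are monotone. At most countably many of these intervals are non-degenerate. An ergodic measure giving mass to one of them is periodic, by the recurrence argument used for (d) above. So the entropy of an ergodic measure is that of its itinerary process, and $h_{\mu'}=h_\mu$.

The inequality for $\scrP$ follows. The point mass at $\beta$ is the only element of $\scrM_c$ carried by $[0,\infty)$. Hence $\mu'$ is the point mass at $\beta_{c'}$ only if $\mu$ is the point mass at $\beta_c$, and the inequality for $\scrP^*$ follows as well.
\eprf

\remark The restriction to $t\leq0$ is necessary. In the quadratic family, $\scrP_c(1)$ is negative at hyperbolic parameters and zero at parameters with an absolutely continuous invariant probability measure, and the two kinds of parameter are interlaced. For $t>0$ the old orbits lose weight as $c$ decreases, while new ones are being born. Monotonicity returns once the combinatorics is held fixed, as we now show.

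\medskip

Let $O$ be a repelling cycle of $f_{c_0}$ other than $\{\beta\}$, and let $O_c$ be its continuation to $c\leq c_0$. Put $r_c=\min\{|x| : x\in O_c\}$ and
$$
X_c := \{x : r_c\leq|f_c^k(x)|\leq\beta_c \mbox{ for all } k\geq0\}.
$$
If $f_c$ is renormalisable and $O_c$ is the cycle on the boundary of the restrictive interval, then $X_c$ consists of the points which never enter the interior of that interval. These are the sets whose pressure functions are compared in \cite{Dobbs}.

\begin{prop}\label{prop:windows}
The sets $X_c$, $c\leq c_0$, are expanding and are continuations of one another. The function $c\mapsto\scrP(t,X_c)$ is strictly increasing for each $t>0$ and strictly decreasing for each $t<0$. If $X_{c_0}$ has positive topological entropy, then $c\mapsto\HD(X_c)$ is strictly increasing.
\end{prop}
\beginpf
A non-repelling cycle has a component of its immediate basin containing $0$. That component misses $\pm O_c$, so it lies in $(-r_c,r_c)$. Its closure contains a point of the non-repelling cycle, and this point cannot be $\pm r_c$. Thus all cycles in $X_c$ are repelling, and $X_c$ is expanding by Ma\~n\'e's theorem.

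The points of $\pm O_c$ and $\pm\beta_c$ form a forward-invariant set, and they never collide as $c$ varies. They cut $\{r_c\leq|x|\leq\beta_c\}$ into a Markov partition whose transition matrix does not depend on $c$. Each admissible sequence codes one point of $X_c$, which moves continuously with $c$. So the sets $X_c$ are continuations of one another.

Continuation is a bijection between invariant measures, and it preserves entropy. Given $c'<c\leq c_0$, cover $[c',c]$ by finitely many of the neighbourhoods in Theorem \ref{thm:main}. We obtain $\varepsilon>0$ such that the exponent of every invariant measure grows by at least $\varepsilon$ from $c$ to $c'$. Hence
$$
\scrP(t,X_{c'})\leq\scrP(t,X_c)-\varepsilon t \quad\mbox{for } t>0,
$$
and the reverse inequality holds for $t<0$. By Bowen's formula (see \cite{MU}), $\HD(X_c)$ is the unique zero of the decreasing function $t\mapsto\scrP(t,X_c)$. This zero is positive when the entropy is, and the last statement follows.
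\eprf

Two questions are left open. We have not treated multipliers in $[0,1]$. For $0<\lambda<1$ the expected sign of $\Lambda(1)$ is reversed, and for general $\ell$ our argument does not apply as it stands. Also, the constant $\kappa$ in Theorem \ref{thm:main} comes from compactness and depends on the expanding set. We do not know whether one constant serves for all expanding sets of a given map.

\begin{thebibliography}{99}

\bibitem{BR} M. Benedicks and A. Rodrigues. Topological entropy for power-law unimodal maps. Preprint, arXiv:2605.12238, 2026.

\bibitem{Dobbs} N. Dobbs. Renormalisation-induced phase transitions for unimodal maps. \emph{Comm. Math. Phys.}, 286:377--387, 2009.

\bibitem{DH} A. Douady and J. H. Hubbard. \emph{\'Etude dynamique des polyn\^omes complexes, I, II}. Publications Math\'ematiques d'Orsay, 1984--85.

\bibitem{EE} J.-P. Eckmann and H. Epstein. Bounds on the unstable eigenvalue for period doubling. \emph{Comm. Math. Phys.}, 128:427--435, 1990.

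\bibitem{FG} T. Firsova and I. Gorbovickis. Equidistribution of critical points of the multipliers in the quadratic family. \emph{Adv. Math.}, 380:107591, 2021.

\bibitem{GS} J. Graczyk and G. \'Swi\c{a}tek. Generic hyperbolicity in the logistic family. \emph{Ann. of Math.}, 146:1--52, 1997.

\bibitem{Katok} A. Katok. Lyapunov exponents, entropy and periodic orbits for diffeomorphisms. \emph{Publ. Math. IH\'ES}, 51:137--173, 1980.

\bibitem{Ledrappier} F. Ledrappier. Some properties of absolutely continuous invariant measures on an interval. \emph{Ergodic Theory Dynam. Systems}, 1:77--93, 1981.

\bibitem{Levin} G. Levin. Multipliers of periodic orbits of quadratic polynomials and the parameter plane. \emph{Israel J. Math.}, 170:285--315, 2009.

\bibitem{LSvS} G. Levin, W. Shen and S. van Strien. Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps. \emph{Nonlinearity}, 33:3970--4012, 2020.

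\bibitem{Lyubich} M. Lyubich. Dynamics of quadratic polynomials, I--II. \emph{Acta Math.}, 178:185--297, 1997.

\bibitem{Mane} R. Ma\~n\'e. Hyperbolicity, sinks and measure in one-dimensional dynamics. \emph{Comm. Math. Phys.}, 100:495--524, 1985.

\bibitem{MU} R. D. Mauldin and M. Urba\'nski. \emph{Graph Directed Markov Systems}. Cambridge University Press, 2003.

\bibitem{dMvS} W. de Melo and S. van Strien. \emph{One-Dimensional Dynamics}. Springer, 1993.

\bibitem{MT} J. Milnor and W. Thurston. On iterated maps of the interval. In \emph{Dynamical Systems}, Lecture Notes in Math. 1342, pages 465--563. Springer, 1988.

\bibitem{PRL} F. Przytycki and J. Rivera-Letelier. Geometric pressure for multimodal maps of the interval. \emph{Mem. Amer. Math. Soc.}, 259(1246), 2019.

\bibitem{Tsujii} M. Tsujii. A simple proof for monotonicity of entropy in the quadratic family. \emph{Ergodic Theory Dynam. Systems}, 20:925--933, 2000.

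\end{thebibliography}

\end{document}
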